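\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbI}{\mathbb I}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dr}{{\rm dr}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Imag}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{Global fluctuations for Brownian motions with penalized collisions:\\ the Gaussian free field in the Lieb--Liniger gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

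\begin{document}
\maketitle

\begin{abstract}
We consider $n$ Brownian motions on a circle whose collisions are penalized with strength $c$. For $c=\infty$ they form a determinantal non-colliding process. For finite $c$ they form the ground state process of the Lieb--Liniger gas. We prove, for every $c>0$, that the height function converges to the Gaussian free field, with the variance of the non-colliding case multiplied by the Luttinger parameter $K(c)$. This confirms Haldane's prediction for the density fluctuations of the gas at all couplings. We also prove that every thermodynamic limit of the process has Gaussian free field fluctuations, and that the number of particles in an interval of length $\ell$ is asymptotically normal with variance $K\pi^{-2}\log \ell+O(1)$. The proof does not sum the form factor series. It uses a sum rule and a lower bound on the whole spectrum to show that a single frequency carries almost all the weight.
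\end{abstract}

\section{Introduction}

A system of non-colliding paths can be read as the level lines of a random surface. The fluctuations of such surfaces are expected to be described by the Gaussian free field, largely irrespective of how the paths interact. For determinantal processes this is by now well understood. Duits \cite{D} proved it for a wide class of non-colliding processes by means of recurrence matrices, and we refer to \cite{H,P} for lozenge tilings. Much less is known when the paths interact strongly and there is no correlation kernel. \emph{In this paper we prove the convergence to the Gaussian free field for the most basic interacting deformation of non-colliding Brownian motions, at every strength of the interaction.}

Let us first recall the determinantal case. Take $n$ Brownian motions on the unit circle and condition them never to meet. This gives Dyson's circular Brownian motion $\theta_1(\tau),\ldots,\theta_n(\tau)$. For a suitable unit of time, the multi-time linear statistic
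\begin{equation}\label{eq:linstat}
X_n(f)=\sum_{m=1}^N\sum_{j=1}^n f(m,\theta_j(\tau_m))
\end{equation}
has Gaussian fluctuations as $n\to\infty$, with limiting variance
\begin{equation}\label{eq:sigma}
\sigma(f)^2=\sum_{m_1,m_2=1}^N\sum_{k\in\bbZ}|k|\,\ee^{-|k||\tau_{m_1}-\tau_{m_2}|}f^{(m_1)}_kf^{(m_2)}_{-k},
\end{equation}
where $f_k^{(m)}$ are the Fourier coefficients of $f(m,\cdot)$, see \cite{Sp}. A variance of the same form appears for the processes in \cite{D}, and it is equivalent to Gaussian free field fluctuations of the height function.

Now let the paths meet, but at a price. We scale the circle to have length $n$ and weight independent Brownian paths $x_j(t)$ by
\begin{equation}\label{eq:FK}
\exp\Big(-2c\sum_{i<j}\int\delta\big(x_i(t)-x_j(t)\big)\,\dd t\Big),\qquad 0<c<\infty .
\end{equation}
For $c=0$ the variance of a linear statistic is of order $n$, and for $c=\infty$ we recover the non-colliding process. In between, \eqref{eq:FK} is the Feynman--Kac weight of the Bose gas of Lieb and Liniger \cite{LL}. In 1981 Haldane \cite{Ha} predicted that this gas is a \emph{Luttinger liquid}. For the density this means that the fluctuations remain those of the Gaussian free field, and that the interaction only changes the unit of time and multiplies the variance by a constant $K(c)$. Our first main result proves this: for every $c>0$,
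\[
X_n(f)-\EE X_n(f)\to N\big(0,K(c)\,\sigma(f)^2\big)
\]
in distribution, where $K(c)>1$ is given by Lieb's integral equation.

The known routes to the Gaussian free field beyond determinantal processes do not lead to this statement. Logarithmic gases have closed equations for their linear statistics or explicit moment formulas \cite{GZ,Sp}. The homogenization method for gradient interfaces \cite{AW,NS} needs a convex interaction. The renormalization group applies to weakly interacting fermions and dimers \cite{BFM,GMT}. The result closest to ours is the theorem of Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} for the six-vertex model with $-1\le\Delta\le-\frac12$. It also starts from a spectral representation, but it then relies on correlation inequalities and on the rotation invariance of the random-cluster model. We have neither.

The Lieb--Liniger gas is solvable by the Bethe ansatz, and there is a large literature that supports Haldane's prediction. The low-lying energies were computed in \cite{BIK}. The matrix elements of the density, called form factors, are determinants \cite{S2}, and their asymptotics are known \cite{KKMST2,SPCI}. Asymptotics of correlation functions were derived from exact formulas in \cite{KKMST1,KKMST2}. These derivations involve series whose convergence, or whose domination by the low-lying states, is assumed. To our knowledge there has been no unconditional proof, even for the variance.

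We avoid the series by using positivity. The Fourier mode of the density with wave number $q$ has a positive spectral measure, whose first moment is known exactly. We prove that \emph{every} eigenstate of momentum $q$ has excitation energy at least $v|q|-O(q^2)$, where $v$ is the speed of sound. This gives an upper bound on the mass of the measure, and the bound is attained only if the measure concentrates at $v|q|$. Two expansions of Slavnov's determinant show that it is attained. A martingale argument then turns the concentration into a Central Limit Theorem, so that no higher correlation function has to be computed. That one frequency should exhaust the sum rule is Feynman's single mode approximation \cite{F}, and the sum rule is used in \cite{CC} to test numerical summations of form factors.

\subsubsection*{Overview of the rest of the paper}
Section \ref{sec:results} contains the model and the results. In Section \ref{sec:spectral} we reduce the Central Limit Theorems to properties of the spectral measures. The lower bound on the spectrum is proved in Section \ref{sec:bottom}, and the two determinant expansions in Section \ref{sec:det}. We combine these in Section \ref{sec:proofs}. The only results on the Bethe ansatz that we quote without proof are Propositions \ref{prop:bethe} and \ref{prop:slavnov}.

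\section{Statement of results}\label{sec:results}

Throughout the paper $c>0$ is fixed. Constants $C$, and those implied by $O(\cdot)$, depend only on $c$ unless we say otherwise.

\subsection{The model}

Consider the operator
\[
H=-\sum_{j=1}^n\partial_j^2+2c\sum_{i<j}\delta(x_i-x_j),
\]
defined by its quadratic form on the symmetric functions in $L^2((\bbR/n\bbZ)^n)$. We have set the density to one, which by scaling is no loss of generality. The lowest eigenvalue $E_0$ is simple. Its normalized eigenfunction $\Psi_0$ is strictly positive, Lipschitz, and invariant under a common translation of all particles. We study the stationary solution of
\begin{equation}\label{eq:SDE}
\dd x_j=\sqrt2\,\dd B_j+2\,\partial_j\log\Psi_0(x)\,\dd t,\qquad t\in\bbR,
\end{equation}
whose law at a fixed time is $\Psi_0^2\,\dd x$. This is the process defined by \eqref{eq:FK} on a time interval that grows to $\bbR$. It is reversible, and on symmetric functions its generator is $-\cL$, where $\cL=\Psi_0^{-1}(H-E_0)\Psi_0$. Thus \eqref{eq:SDE} is a Doob transform like the stationary examples in \cite{D}, with a Robin condition instead of a Dirichlet condition on the walls of the Weyl chamber.

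Put $\Theta(u)=2\arctan(u/c)$. For $Q>0$ let
\[
\cK g(u)=\frac1{2\pi}\int_{-Q}^Q\Theta'(u-w)g(w)\,\dd w,\qquad u\in\bbR .
\]
The kernel is positive and $\cK$ is a strict contraction on $L^\infty[-Q,Q]$. Hence $Z=1+\cK Z$ has a unique solution, and $\int_{-Q}^QZ$ increases continuously from $0$ to $\infty$ with $Q$. We fix $Q$, the Luttinger parameter $K$ and the speed of sound $v$ by
\begin{equation}\label{eq:K}
\int_{-Q}^QZ(u)\,\dd u=2\pi,\qquad K=Z(Q)^2,\qquad v=\frac{2\pi}{K}.
\end{equation}
Note that $K>1$, and that $K\to1$ as $c\to\infty$.

\subsection{Fluctuations of linear statistics}

On the global scale we use the variables
\[
\theta_j(\tau)=\frac{2\pi}{n}\,x_j\Big(\frac{n\tau}{2\pi v}\Big)\in\bbR/2\pi\bbZ .
\]

\begin{theorem}\label{th:global}
Let $c>0$ and $\tau_1,\ldots,\tau_N\in\bbR$. Let $f(m,\cdot)$ be real functions in the Sobolev space $H^1(\bbR/2\pi\bbZ)$. Then the linear statistic \eqref{eq:linstat} satisfies
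\[
X_n(f)-\EE X_n(f)\to N\big(0,K\sigma(f)^2\big)
\]
in distribution as $n\to\infty$, with $\sigma(f)^2$ as in \eqref{eq:sigma}. The variance converges as well.
\end{theorem}

We may also let $n\to\infty$ first and rescale afterwards. Extend the configuration periodically to $\bbR$. By a \emph{thermodynamic limit} we mean a family $(\eta_t)_{t\in\bbR}$ of point processes on $\bbR$ that is the limit of these configurations along some sequence of $n$, in the sense of finite dimensional distributions and the vague topology. Such limits exist by compactness. Indeed, the intensity is one, and the increment of $\sum_jF(x_j)$ over a time $t$ has second moment at most $2t\int F'^2$.

\begin{theorem}\label{th:line}
Let $(\eta_t)$ be any thermodynamic limit. Let $F_1,\ldots,F_N\in C_c^\infty(\bbR)$ be real and write $\hat F(p)=\int F(x)\ee^{-\ii px}\dd x$. Then, as $\ell\to\infty$,
\[
\sum_{m=1}^N\Big(\sum_{x\in\eta_{\ell\tau_m/v}}F_m(x/\ell)-\ell\int F_m\Big)
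\]
converges in distribution to a centered normal variable with variance
\[
\frac{K}{4\pi^2}\sum_{m_1,m_2=1}^N\int_\bbR|p|\,\ee^{-|p||\tau_{m_1}-\tau_{m_2}|}\hat F_{m_1}(p)\hat F_{m_2}(-p)\,\dd p .
\]
\end{theorem}

The next result holds uniformly on all scales. It extends the theorem of Costin and Lebowitz \cite{CL}, which corresponds to $K=1$.

\begin{theorem}\label{th:count}
Let $\mathcal N_{n,\ell}$ be the number of particles in an arc of length $\ell$ at a fixed time. For all $2\le\ell\le n/2$,
\[
\Big|\Var\mathcal N_{n,\ell}-\frac K{\pi^2}\log\ell\Big|\le C .
\]
Moreover, $(\mathcal N_{n,\ell}-\ell)/\sqrt{\log\ell}\to N(0,K/\pi^2)$ in distribution whenever $\ell\to\infty$ with $\ell\le n/2$.
\end{theorem}

\subsection{The spectral measures}

For $k\in\bbZ$ put
\[
q_k=\frac{2\pi k}{n},\qquad X_k=\sum_{j=1}^n\ee^{\ii q_kx_j},\qquad S_k=\EE|X_k|^2 .
\]
By translation invariance, functions of $\cL$ applied to different $X_k$ are orthogonal. Let $\nu_k$ be the spectral measure of $X_k$ for $\cL$, which is known in physics as the dynamic structure factor. Its mass is $S_k$. Its first moment is the Dirichlet form of $X_k$, so that we have the sum rule
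\begin{equation}\label{eq:sumrule}
\int\omega\,\dd\nu_k(\omega)=\EE\sum_j|\partial_jX_k|^2=nq_k^2=K|k|\cdot v|q_k| .
\end{equation}
All our results follow from the next theorem, which says that $\nu_k$ is close to a point mass of size $K|k|$ at $v|q_k|$.

\begin{theorem}\label{th:spectral}
There are $C_0>0$ and $0<q_*\le\frac12$, with $C_0q_*\le\frac12$, such that the following holds for all large $n$. For $0<|q_k|\le q_*$ define
\[
\omega_k=v|q_k|(1-C_0|q_k|),\qquad \delta_k=1-\frac{\omega_kS_k}{nq_k^2}=1-(1-C_0|q_k|)\frac{S_k}{K|k|}.
\]
\begin{enumerate}
\item[(i)] The measure $\nu_k$ is supported in $[\omega_k,\infty)$. By \eqref{eq:sumrule} it follows that $0\le\delta_k\le1$ and $S_k\le2K|k|$.
\item[(ii)] For each fixed $k\neq0$ we have $\delta_k\to0$ as $n\to\infty$.
\item[(iii)] We have $\sum_{0<|q_k|\le q_*}\delta_k/|k|\le C$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (iii), the average of $\delta_k$ over a dyadic block of $k$ exceeds a given $\eps>0$ for at most $C/\eps$ blocks. We do not exclude that these blocks move with $n$. For this reason Theorem \ref{th:line} is stated for thermodynamic limits, and not for every intermediate scale $1\ll\ell_n\ll n$. We also do not prove that the thermodynamic limit is unique.
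\end{remark}

\begin{remark}
Part (i) supplies the bound on $S_k$ that is needed in the argument of Pitaevskii and Stringari \cite{PS} against Bose--Einstein condensation. Let $a_k$ annihilate the plane wave $\ee^{\ii q_kx}$ and let $N_k=\langle\Psi_0,a_k^*a_k\Psi_0\rangle$. We have $[X_{-k},a_k^*a_0]=a_0^*a_0-a_k^*a_k$, so the Cauchy--Schwarz inequality gives $|N_0-N_k|^2\le4S_kn(N_k+1)$. As $N_k\le n$, we get $N_0^2/k\le Cn(N_k+1)$ for $0<q_k\le q_*$. Summing over $k$ gives $N_0\le Cn/\sqrt{\log n}$. Hence the ground state has no condensate, for any $c>0$.
\end{remark}

\subsection{Connection to the Gaussian free field}

Lift the paths $\theta_j$ continuously to $\bbR$ and define the centered height function
\[
h_n(\tau,\theta)=\sum_{j=1}^n\Big\lfloor\frac{\theta-\theta_j(\tau)}{2\pi}\Big\rfloor-\frac{n\theta}{2\pi}.
\]
This is a function on the cylinder $\bbR\times\bbR/2\pi\bbZ$ that jumps by one across each path. Another choice of lifts changes it by a constant. For a smooth real $\phi$ with compact support on the cylinder we use the normalization of \cite{D},
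\[
\langle h_n,\phi\rangle_\nabla=-\pi\iint h_n\,\Delta\phi\,\dd\tau\,\dd\theta,\qquad
\|\phi\|_\nabla^2=\pi\iint|\nabla\phi|^2\,\dd\tau\,\dd\theta .
\]
The Gaussian free field modulo constants is the linear family of centered normal variables indexed by $\phi$ with variances $\|\phi\|_\nabla^2$.

\begin{theorem}\label{th:GFF}
For every $c>0$ the field $K^{-1/2}h_n$ converges to the Gaussian free field on the cylinder. That is, for every $\phi$ as above,
\[
\langle h_n,\phi\rangle_\nabla\to N\big(0,K\|\phi\|_\nabla^2\big)
\]
in distribution as $n\to\infty$.
\end{theorem}

\section{From linear statistics to the spectral measures}\label{sec:spectral}

In this section we assume part (i) of Theorem \ref{th:spectral}. Nothing else about the interaction is used. For $f=\sum_kf_k\ee^{\ii q_kx}$ on $\bbR/n\bbZ$ we write
\[
X(f)=\sum_jf(x_j),\qquad \|f\|^2=\sum_k|k||f_k|^2,
\]
and $X_t(f)$ for the value of $X(f)$ at time $t$. Then $\Var X(f)=\sum_{k\ne0}S_k|f_k|^2$. We first bound the high frequencies.

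\begin{lemma}\label{lem:tail}
For $0<b\le q_*$ we have $\sum_{|q_k|>b}S_k/k^2\le C\log(1/b)$.
\end{lemma}
\begin{proof}
The terms with $|q_k|\le q_*$ are controlled by $S_k\le2K|k|$. Let $k_*=\lfloor q_*n/2\pi\rfloor$ and let $F(x)=\sum_{|k|<k_*}(1-|k|/k_*)\ee^{\ii q_kx}\ge0$ be the Fej\'er kernel. For any $m\in\bbZ$,
\[
\sum_{|k|<k_*}\Big(1-\frac{|k|}{k_*}\Big)S_{m+k}
=\EE\sum_{i,j}\ee^{\ii q_m(x_i-x_j)}F(x_i-x_j)\le\EE\sum_{i,j}F(x_i-x_j)\le\sum_{|k|<k_*}S_k\le Cn^2 .
\]
So the sum of $S_k$ over any $k_*$ consecutive integers is $O(n^2)$. This gives $\sum_{|k|>k_*}S_k/k^2\le C$.
\end{proof}

We denote the quadratic Wasserstein distance between two laws by $\mathcal W$.

\begin{proposition}\label{prop:normal}
Let $0<b\le q_*/2$ and let $\varpi$ be a probability measure on a bounded time interval. Let $f_s=\sum_{0<|q_k|\le b}f_{s,k}\ee^{\ii q_kx}$ be a bounded measurable family of real functions. Put $\cX=\int X_s(f_s)\,\varpi(\dd s)$ and
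\[
\Sigma^2=K\sum_k|k|\iint\ee^{-v|q_k||s-s'|}f_{s,k}f_{s',-k}\,\varpi(\dd s)\varpi(\dd s').
\]
Then
\[
\mathcal W\big(\cX,N(0,\Sigma^2)\big)^2\le C\int\sum_k(b+\delta_k)\,|k||f_{s,k}|^2\,\varpi(\dd s).
\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be the Fourier multiplier $v|q_k|$. Put
\[
R(g)=X(\Lambda g)-\cL X(g),\qquad g_t=\int_{s>t}\ee^{-(s-t)\Lambda}f_s\,\varpi(\dd s).
\]
We apply It\^o's formula to $X_t(\ee^{-(s-t)\Lambda}f_s)$ for $t\in(-\infty,s]$. For fixed $n$ this process decays exponentially as $t\to-\infty$. After integrating over $s$ we obtain
\[
\cX=\int R(g_t)(x(t))\,\dd t+\mathcal M,\qquad \mathcal M=\sqrt2\sum_j\int g_t'(x_j(t))\,\dd B_j(t).
\]

We start with the first term, for which we use the $H^{-1}$ estimate of Kipnis and Varadhan \cite{KV}. The kernel $\ee^{-\omega|t|}$ has integral $2/\omega$. By reversibility, the spectral theorem and Young's inequality,
\[
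\EE\Big(\int R(g_t)\,\dd t\Big)^2=\iint\big\langle R(g_t),\ee^{-|t-t'|\cL}R(g_{t'})\big\rangle\,\dd t\,\dd t'
\le2\int\big\langle R(g_t),\cL^{-1}R(g_t)\big\rangle\,\dd t .
\]
The Fourier modes contribute separately. By \eqref{eq:sumrule} and the bound on the support of $\nu_k$, the mode $k$ has the weight
\[
\int\frac{(\omega-v|q_k|)^2}{\omega}\,\dd\nu_k(\omega)\le nq_k^2-2v|q_k|S_k+\frac{v^2q_k^2S_k}{\omega_k}\le nq_k^2\big(\delta_k+C|q_k|\big).
\]
By Minkowski's and Jensen's inequalities, the Fourier coefficients of $g_t$ satisfy
\[
nq_k^2\int|g_{t,k}|^2\,\dd t\le\tfrac12K|k|\int|f_{s,k}|^2\,\varpi(\dd s).
\]
Hence the second moment of the first term obeys the bound in the statement.

The martingale $\mathcal M$ has quadratic variation $\langle\mathcal M\rangle=2\int X_t(g_t'^2)\,\dd t$. The intensity is one, so Parseval's identity gives
\[
\EE\langle\mathcal M\rangle=2\int\sum_knq_k^2|g_{t,k}|^2\,\dd t=\Sigma^2 .
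\]
The function $g_t'^2$ only contains frequencies $|q_k|\le q_*$. Therefore
\[
\Var X(g_t'^2)\le2K\|g_t'^2\|^2\le8K\|g_t'\|_\infty^2\|g_t'\|^2 .
\]
In the last step we used that $\|u\|^2$ is a constant multiple of the double integral of $|u(x)-u(y)|^2/\sin^2(\pi(x-y)/n)$. For $g=\ee^{-r\Lambda}f_s$ we clearly have $\|g'\|\le C\min(b,1/r)\|f_s\|$. The same bound holds for $\|g'\|_\infty$, because
\[
\|g'\|_\infty^2\le\|f_s\|^2\sum_{0<|q_k|\le b}\frac{q_k^2}{|k|}\ee^{-2v|q_k|r}\le C\min(b,1/r)^2\|f_s\|^2 .
\]
With Jensen's inequality we find
\[
\EE\big|\langle\mathcal M\rangle-\Sigma^2\big|\le C\int\|f_s\|^2\,\varpi(\dd s)\int_0^\infty\min(b,1/r)^2\,\dd r\le Cb\int\|f_s\|^2\,\varpi(\dd s).
\]
Finally, $\mathcal M=B(\langle\mathcal M\rangle)$ for a standard Brownian motion $B$, for which $\langle\mathcal M\rangle$ is a stopping time. So $\EE(\mathcal M-B(\Sigma^2))^2=\EE|\langle\mathcal M\rangle-\Sigma^2|$, and the statement follows.
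\end{proof}

\section{The bottom of the spectrum}\label{sec:bottom}

\subsection{Preliminaries}

Let $\bbI=\bbZ+\frac{n+1}2$. To a vector $\lambda\in\bbR^n$ we associate the counting function and the Gaudin matrix
\[
\xi_\lambda(u)=nu+\sum_{m=1}^n\Theta(u-\lambda_m),\qquad
G(\lambda)_{jl}=\delta_{jl}\,\xi_\lambda'(\lambda_j)-\Theta'(\lambda_j-\lambda_l).
\]
The matrix $G(\lambda)$ is the Jacobian of $\lambda\mapsto(\xi_\lambda(\lambda_j))_j$. It equals $n$ times the identity plus the Laplacian of a graph with nonnegative weights. Uniformly in $\lambda$ we have
\begin{equation}\label{eq:xi}
n\le\xi_\lambda'\le Cn,\qquad |\xi_\lambda^{(m)}|\le C_mn\quad(m\ge1).
\end{equation}
The second bound also holds in the strip $|\Imag u|\le c/2$.

\begin{proposition}[\cite{Do,LL,YY}]\label{prop:bethe}
For distinct $I_1,\ldots,I_n\in\bbI$, the Bethe equations $\xi_\lambda(\lambda_j)=2\pi I_j$ have a unique real solution $\lambda$. The symmetric function given for $0\le x_1<\cdots<x_n\le n$ by
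\begin{equation}\label{eq:psi}
\psi_\lambda(x)=\sum_{\pi\in \mathfrak S_n}\prod_{j<l}\Big(1-\frac{\ii c}{\lambda_{\pi(l)}-\lambda_{\pi(j)}}\Big)\ee^{\ii\sum_j\lambda_{\pi(j)}x_j}
\end{equation}
is an eigenfunction of $H$ with energy $E=\sum\lambda_j^2$ and momentum $\sum\lambda_j=q_k$, where $k=\sum I_j$. The normalized functions $\Psi_\lambda$, indexed by the sets $\{I_j\}$, form an orthonormal basis of the symmetric functions. The ground state corresponds to $I_j=j-\frac{n+1}2$.
\end{proposition}

For a function $f$ on $\bbR$, let $f^\dr$ be the solution of $f^\dr=f+\cK f^\dr$. Thus $Z=1^\dr$. The kernel of $\cK$ is symmetric, so $\int_{-Q}^Qf^\dr g=\int_{-Q}^Qfg^\dr$. The dressed energy is the even function $\eps=(u^2-\mu)^\dr$, where the constant $\mu$ is chosen such that $\eps(\pm Q)=0$. The following facts are standard \cite{KBI}, and we include the short proof.

\begin{lemma}\label{lem:eps}
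We have $\eps'(u)\ge2u$ for $u\ge0$, and $Z(Q)\eps'(Q)=2\pi$.
\end{lemma}
\begin{proof}
Integration by parts gives $\eps'=(2u)^\dr$. On odd functions, $\cK$ acts on $[0,Q]$ with a kernel proportional to $\Theta'(u-w)-\Theta'(u+w)\ge0$. This proves the inequality.

Integration by parts also gives $Z'=r^\dr$ with $r(u)=-\frac{Z(Q)}{2\pi}\big(\Theta'(u-Q)-\Theta'(u+Q)\big)$. Hence
\[
4QZ(Q)-4\pi=\int_{-Q}^Q2uZ'(u)\,\dd u=\int_{-Q}^Q\eps'r=-2Z(Q)\big(\eps'(Q)-2Q\big),
\]
which is the stated identity.
\end{proof}

\subsection{An exact formula for the energy}

Fix any eigenstate $\lambda$ and write $\xi=\xi_\lambda$. Define
\[
D(g)=\sum_{j=1}^ng(\lambda_j)-\frac1{2\pi}\int_{-Q}^Qg(u)\xi'(u)\,\dd u .
\]
Inserting $\xi'=n+\sum_j\Theta'(\cdot-\lambda_j)$ gives $D(f^\dr)=\sum_jf(\lambda_j)-\frac n{2\pi}\int_{-Q}^Qf^\dr$. We apply this to the functions $1$, $u^2-\mu$ and $\Theta'(u-\cdot)$, and obtain
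\begin{equation}\label{eq:three}
D(Z)=0,\qquad E-E_0=D(\eps)-D_0(\eps),\qquad \xi'(u)-nZ(u)=D\big(\Theta'(u-\cdot)^\dr\big).
\end{equation}
Here $D_0$ is the functional $D$ of the ground state.

Put $\tilde g(y)=g(\xi^{-1}(2\pi y))$ and $y_\pm=\xi(\pm Q)/2\pi$. Then
\[
D(g)=\sum_j\tilde g(I_j)-\int_{y_-}^{y_+}\tilde g(y)\,\dd y .
\]
By \eqref{eq:xi}, the length $y_+-y_-$ is comparable to $n$, and each derivative of $\tilde g$ gains a factor $1/n$.

We call a point of $\bbI$ a \emph{particle} if it is one of the $I_j$ and lies outside $[y_-,y_+]$. We call it a \emph{hole} if it lies in $[y_-,y_+]$ and is not one of the $I_j$. Particles and holes are called \emph{defects}. Let $d$ be the sum of the distances from the defects to the set $\{y_-,y_+\}$. There are at most $d+4$ defects. So $D(g)=O(d+1)$ if $g$ and $g'$ are bounded, and by \eqref{eq:three}
\begin{equation}\label{eq:xiZ}
\xi'(u)=nZ(u)+O(d+1),\qquad u\in\bbR .
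\end{equation}
Choose $\hat y_\pm\in\bbI+\frac12$ with $|\hat y_\pm-y_\pm|\le\frac12$ such that $[\hat y_-,\hat y_+]$ and $[y_-,y_+]$ contain the same points of $\bbI$. The function $\tilde\eps$ is negative on $(y_-,y_+)$ and positive outside $[y_-,y_+]$. The Euler--Maclaurin formula for the midpoint rule therefore gives
\begin{equation}\label{eq:EM}
D(\eps)=\sum_{\text{defects }y}|\tilde\eps(y)|+\sum_\pm|\tilde\eps'(y_\pm)|\Big(\frac{(\hat y_\pm-y_\pm)^2}2-\frac1{24}\Big)+O(n^{-2}).
\end{equation}
By \eqref{eq:xiZ}, Lemma \ref{lem:eps} and \eqref{eq:K},
\begin{equation}\label{eq:slope}
|\tilde\eps'(y_\pm)|=\frac{2\pi\eps'(Q)}{\xi'(\pm Q)}=\frac{2\pi v}{n}+O\Big(\frac{d+1}{n^2}\Big).
\end{equation}
All these estimates are uniform over the eigenstates.

\begin{lemma}\label{lem:ground}
The ground state satisfies $\xi'(u)=nZ(u)+O(1)$, $\lambda_n=-\lambda_1=Q+O(1/n)$ and
\[
D_0(\eps)=-\frac1{12}\cdot\frac{2\pi v}{n}+O(n^{-2}).
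\]
\end{lemma}
\begin{proof}
By symmetry $y_-=-y_+$. The midpoint rule gives $\sum_j\tilde Z(I_j)=\int_{-n/2}^{n/2}\tilde Z+O(1/n)$. Since $D(Z)=0$ and $Z\ge1$, it follows that $y_+=n/2+O(1/n)$. For large $n$ there are thus no defects, and $\hat y_\pm=\pm n/2$. The statements now follow from \eqref{eq:xi}, \eqref{eq:xiZ}, \eqref{eq:EM} and \eqref{eq:slope}.
\end{proof}

\subsection{The lower bound}

For states with a bounded number of defects, \eqref{eq:EM} reproduces the finite size spectrum of \cite{BIK}. We need a bound that is valid for all states.

\begin{proposition}\label{prop:landau}
There are $q_*,C>0$ such that, for large $n$, every eigenstate with momentum $0<|q_k|\le q_*$ satisfies
\[
E-E_0\ge v|q_k|-Cq_k^2 .
\]
\end{proposition}
\begin{proof}
We may assume that $E-E_0\le2v|q_k|$. By Lemma \ref{lem:eps} we have $|\eps(u)|\ge|u^2-Q^2|$ on $\bbR$. The sum over the defects in \eqref{eq:EM} is therefore at least $d/(Cn)$, while the other terms are $O(1/n)$. Together with \eqref{eq:three} and Lemma \ref{lem:ground}, this gives
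\[
d+1\le C|k|\le Cq_*n .
\]
For small $q_*$ each defect is thus close to exactly one of the edges $y_\pm$, on the scale $n$. We expand $\tilde\eps$ around that edge and use \eqref{eq:slope}. The terms $-\frac1{24}$ cancel against $D_0(\eps)$, and we obtain
\begin{equation}\label{eq:energy}
E-E_0=\frac{2\pi v}{n}\Big(d+\sum_\pm\frac{(\hat y_\pm-y_\pm)^2}2\Big)+O(q_k^2).
\end{equation}
It remains to show that the bracket is at least $|k|$.

Let $n_+$ be the number of particles minus the number of holes at the right edge. Slide the $I_j$ near this edge to the left until they are densely packed. This lowers $\sum I_j$ by an integer $N_+\ge0$, and the packed configuration ends at $\hat y_++n_+$. Counting particles with a plus sign and holes with a minus sign, we have $\sum\pm(y-\hat y_+)=N_++n_+^2/2$. The contribution of the right edge to the bracket is therefore
\[
\sum\pm(y-y_+)+\frac{(\hat y_+-y_+)^2}2=N_++\frac{(n_++\hat y_+-y_+)^2}{2}\ge N_+ .
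\]
In the same way, packing the left edge raises $\sum I_j$ by some $N_-\ge0$, and the left edge contributes at least $N_-$. In particular $N_++N_-\le d+1$.

After both packings we have $n$ consecutive points of $\bbI$, and their sum is $nm$ for an integer $m$. Hence $k=nm+N_+-N_-$. Both $|k|$ and $N_++N_-$ are at most $Cq_*n$. So $m=0$ if $q_*$ is small, and then $|k|\le N_++N_-$.
\end{proof}

\section{Expansions of Slavnov's determinant}\label{sec:det}

In this section $\lambda_1<\cdots<\lambda_n$ are the roots of the ground state, $I_j=j-\frac{n+1}2$ and $\xi=\xi_\lambda$. We write $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\infty$ for the trace norm, the Hilbert--Schmidt norm and the operator norm of a matrix.

\subsection{Preliminaries}

Represent the positions by $x_j\in[0,n)$ and put $Y=\frac1n\sum_jx_j$. The Fourier series of the sawtooth function gives
\begin{equation}\label{eq:Y}
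Y-\frac n2=-\sum_{k\ne0}\frac{X_k}{2\pi\ii k},\qquad \Var Y=\frac1{2\pi^2}\sum_{k\ge1}\frac{S_k}{k^2}.
\end{equation}
This statistic is special because multiplication by $\ee^{\ii\beta Y}$ shifts all the roots in \eqref{eq:psi} by $\beta/n$. Its matrix elements are therefore scalar products of an eigenfunction with a function of the form \eqref{eq:psi}. Such scalar products were computed by Slavnov \cite{S1}, and the norms by Gaudin and Korepin \cite{Ko}. See also \cite{KBI}. The two formulas combine to the following.

\begin{proposition}[\cite{Ko,S1}]\label{prop:slavnov}
Let $\lambda'$ solve the Bethe equations with numbers $I'_l$, and let $\beta\in\bbR$. Put $\mu_l=\lambda'_l+\beta/n$ and $\varphi_l=\frac12\xi(\mu_l)-\pi I'_l$. Then
\[
\big|\langle\Psi_{\lambda'},\ee^{-\ii\beta Y}\Psi_0\rangle\big|^2=W\,\frac{(\det\Omega)^2}{\det G(\lambda)\det G(\lambda')},
\]
where
\begin{align}
W&=\prod_{j,l=1}^n\frac{|\mu_l-\lambda_j+\ii c|^2}{|\lambda_l-\lambda_j+\ii c|\,|\mu_l-\mu_j+\ii c|},\notag\\
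\Omega_{jl}&=2\Imag\Big[\ee^{\ii\varphi_l}\Big(\frac1{\mu_l-\lambda_j}-\frac1{\mu_l-\lambda_j-\ii c}\Big)\Big]
=\frac{2\sin\varphi_l}{\mu_l-\lambda_j}-2\,\frac{(\mu_l-\lambda_j)\sin\varphi_l+c\cos\varphi_l}{(\mu_l-\lambda_j)^2+c^2}.\label{eq:Omega}
\end{align}
The singularities at $\mu_l=\lambda_j$ are removable.
\end{proposition}

Up to the sign of each column and a factor depending only on $l$, the entry $\Omega_{jl}$ is the derivative with respect to $\lambda_j$ of the transfer matrix eigenvalue at $\mu_l$. This is the form in which Slavnov's formula is often written.

Define $M(\beta)_{jl}=\Omega_{j,l}/\xi'(\lambda_j)$. Let $M_0$ be this matrix for $\lambda'=\lambda$ and $\beta=0$, in which case $\Omega=G(\lambda)$. The proposition then reads
\begin{equation}\label{eq:overlap}
\big|\langle\Psi_{\lambda'},\ee^{-\ii\beta Y}\Psi_0\rangle\big|^2=W\,\frac{\det G(\lambda)}{\det G(\lambda')}\Big(\frac{\det M(\beta)}{\det M_0}\Big)^2 .
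\end{equation}

We collect three estimates. First, let $w(u)=\log|u+\ii c|$. Then $\log W$ is the sum over $j,l$ of
\[
w(\mu_l-\lambda_j)+w(\lambda_l-\mu_j)-w(\lambda_l-\lambda_j)-w(\mu_l-\mu_j),
\]
which is a mixed second difference. Hence
\begin{equation}\label{eq:W}
|\log W|\le C\Big(\sum_j|\mu_j-\lambda_j|\Big)^2 .
\end{equation}
Second, if $b_1,\ldots,b_n$ are functions on $[-\frac12,\frac12]$ with $C^2$ norms $O(1)$, then
\begin{equation}\label{eq:trace}
\Big\|\Big(\frac1n\,b_l(I_j/n)\Big)_{j,l}\Big\|_1\le C .
\end{equation}
To see this, extend the $b_l$ to periodic functions on a longer interval and expand them in Fourier series. The $m$-th mode gives a matrix of rank one and norm $O(1/(1+m^2))$.

Third, let $p(y)=\xi^{-1}(2\pi ny)$, so that $\lambda_j=p(I_j/n)$. By \eqref{eq:xi} the derivatives of $p$ are bounded and $p'$ is bounded below, uniformly in $n$. The matrix $M_0-I$ has entries $-\Theta'(\lambda_j-\lambda_l)/\xi'(\lambda_j)=O(1/n)$, and \eqref{eq:trace} applies to it. Since $G(\lambda)\ge nI$, we conclude that
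\begin{equation}\label{eq:M0}
\|M_0^{-1}\|_\infty\le C,\qquad \|M_0^{-1}-I\|_1\le C .
\end{equation}

\subsection{The variance of the height}

The coefficient of $\log n$ below is the one expected from \cite{KKMST1,KKMST2}. What matters for us is that the error is bounded.

\begin{proposition}\label{prop:var}
We have $\sum_{k\ge1}S_k/k^2=K\log n+O(1)$.
\end{proposition}
\begin{proof}
Take $\lambda'=\lambda$ and write $\varphi_l=\pi t_l$. Then $\mu_l=p((I_l+t_l)/n)$ and
\[
t_l=\beta z_l+\beta^2\tilde z_l+O(\beta^3),\qquad z_l=\frac{\xi'(\lambda_l)}{2\pi n},\qquad \tilde z_l=O(1/n).
\]
We split $M(\beta)=U(\beta)+T(\beta)$ with
\[
U_{jl}=\frac{\sin\pi t_l}{\pi(l-j+t_l)},\qquad
T_{jl}=\frac1n\Imag\Big[\ee^{\ii\pi t_l}\,J\Big(\frac{I_j}n,\frac{I_l+t_l}n\Big)\Big],
\]
where
\[
\pi J(y,y')=\frac{p'(y)}{p(y')-p(y)}-\frac1{y'-y}-\frac{p'(y)}{p(y')-p(y)-\ii c}.
\]
The function $J$ is smooth, with derivatives that are bounded on compact sets uniformly in $n$. We use the subscripts $1$ and $2$ for the coefficients of $\beta$ and $\beta^2$. By \eqref{eq:trace}, the matrices $T_1$ and $T_2$ have bounded trace norms. Furthermore,
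\[
(U_1)_{ll}=0,\quad (U_2)_{ll}=-\frac{\pi^2z_l^2}6,\qquad
(U_1)_{jl}=\frac{z_l}{l-j},\quad (U_2)_{jl}=\frac{\tilde z_l}{l-j}-\frac{z_l^2}{(l-j)^2}\quad(j\ne l).
\]
By Hilbert's inequality, $U_1$ and $U_2$ have bounded operator norms.

For fixed $n$, the logarithm of the left-hand side of \eqref{eq:overlap} is $-\beta^2\Var Y+O(\beta^4)$. By \eqref{eq:W} we have $|\log W|\le C\beta^2$. Comparing the coefficients of $\beta^2$ and using \eqref{eq:M0}, we find
\[
\Var Y=\Tr(M_0^{-1}M_1)^2-2\Tr M_0^{-1}M_2+O(1)=\Tr U_1^2-2\Tr U_2+O(1).
\]
Since $\pi^2/3=\sum_{m\ne0}m^{-2}$, we have
\begin{align*}
\Tr U_1^2-2\Tr U_2&=\frac{\pi^2}3\sum_{l=1}^nz_l^2-\sum_{j\ne l}\frac{z_jz_l}{(j-l)^2}\\
&=\sum_{l=1}^nz_l^2\sum_{j\in\bbZ\setminus\{1,\ldots,n\}}\frac1{(j-l)^2}+\frac12\sum_{j\ne l}\frac{(z_j-z_l)^2}{(j-l)^2}.
\end{align*}
By \eqref{eq:xi} we have $|z_j-z_l|\le C|j-l|/n$. So the last sum is $O(1)$, and the first is $(z_1^2+z_n^2)\log n+O(1)$. Lemma \ref{lem:ground} gives $z_1=z_n=Z(Q)/2\pi+O(1/n)$. Hence $\Var Y=\frac K{2\pi^2}\log n+O(1)$, and the statement follows from \eqref{eq:Y}.
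\end{proof}

\subsection{One particle and one hole}

The following limit is known from the asymptotic analysis of form factors \cite{KKMST2,SPCI}. We derive it directly from \eqref{eq:overlap}.

\begin{proposition}\label{prop:ff}
Fix $k\ge1$ and let $n-k<h\le n$. Let $\lambda'$ be the state with $I'_h=I_h+k$ and $I'_l=I_l$ for $l\ne h$. Then, uniformly in $h$,
\[
\lim_{n\to\infty}\big|\langle\Psi_{\lambda'},X_k\Psi_0\rangle\big|=Z(Q).
\]
\end{proposition}
\begin{proof}
In this proof the constants may depend on $k$. Subtracting the two systems of Bethe equations gives $\bar G(\lambda'-\lambda)=2\pi k\,e_h$, where $\bar G$ is the average of $G$ over the segment from $\lambda$ to $\lambda'$. The matrix $\bar G$ is again $nI$ plus a graph Laplacian. Its inverse thus has nonnegative entries and column sums $1/n$. Hence $\sum_l|\lambda'_l-\lambda_l|=2\pi k/n$, and this has three consequences.
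\begin{itemize}
\item We have $\xi_{\lambda'}-\xi=O(1/n)$, so that $\xi(\lambda'_l)=2\pi I'_l+O(1/n)$ for all $l$.
\item The absolute values of the entries of $G(\lambda')-G(\lambda)$ have sum $O(1)$. As $G(\lambda)\ge nI$, it follows that $\det G(\lambda')/\det G(\lambda)\to1$.
\item By \eqref{eq:W}, the value of $W$ at $\beta=0$ tends to $1$.
\end{itemize}

The state $\Psi_{\lambda'}$ has momentum $q_k$ and is orthogonal to $\Psi_0$. We divide \eqref{eq:overlap} by $\beta^2$, let $\beta\to0$ and use \eqref{eq:Y}. This gives
\begin{equation}\label{eq:ffder}
\frac{|\langle\Psi_{\lambda'},X_k\Psi_0\rangle|}{2\pi k}=(1+o(1))\,\Big|\frac{\dd}{\dd\beta}\frac{\det M(\beta)}{\det M_0}\Big|_{\beta=0}.
\end{equation}
The second expression in \eqref{eq:Omega} is analytic in $\beta$ on the complex disc $|\beta|\le r$, where $r=n^{-2/3}$. We will estimate $\det M(\beta)$ uniformly on the circle $|\beta|=r$.

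For $l\neq h$ we have $\lambda'_l-\lambda_l=O(n^{-2})$. Hence $\mu_l-\lambda_l=O(r/n)$ and
\[
\varphi_l=\tfrac12\xi'(\lambda_l)(\mu_l-\lambda_l)\big(1+O(r/n)\big)=O(r).
\]
Moreover $|\lambda_l-\lambda_j|\ge|l-j|/(Cn)$. So \eqref{eq:Omega} gives, for $l\ne h$,
\begin{equation}\label{eq:entries}
(M-M_0)_{ll}=O(r^2),\qquad (M-M_0)_{jl}=O\Big(\frac r{|j-l|}\Big)\quad(j\ne l).
\end{equation}
Let $\hat M$ be the matrix $M$ with its column $h$ replaced by column $h$ of $M_0$. By \eqref{eq:entries}, both $\|\hat M-M_0\|_2^2$ and $\Tr(\hat M-M_0)$ are $O(nr^2)=O(n^{-1/3})$. By \eqref{eq:M0}, the matrix $A=M_0^{-1}(\hat M-M_0)$ then satisfies $\|A\|_2\to0$ and $\Tr A\to0$. Since $\log\det(I+A)=\Tr A+O(\|A\|_2^2)$, we obtain
\[
\frac{\det\hat M}{\det M_0}\to1,\qquad \|\hat M^{-1}\|_\infty\le C .
\]

Let $a$ be column $h$ of $M$. By Lemma \ref{lem:ground} we have $\lambda'_h=Q+O(1/n)$ and
\[
\varphi_h=\tfrac12\beta Z(Q)+O(1/n),\qquad \xi(\mu_h)-\xi(\lambda_j)=2\pi(h+k-j)+O(r).
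\]
Note that $h+k-j\ge1$ for all $j$. From \eqref{eq:Omega} we therefore get
\[
a_j=O\Big(\frac r{h+k-j}+\frac1n\Big),\qquad a_h=\frac{\beta Z(Q)}{2\pi k}\,(1+o(1)).
\]
In particular, $a$ has Euclidean norm $O(n^{-1/2})$. By \eqref{eq:entries} and the bound on the entries of $M_0-I$, so does row $h$ of $\hat M-I$. Cramer's rule now gives
\[
\frac{\det M}{\det\hat M}=(\hat M^{-1}a)_h=a_h-\big((\hat M-I)\hat M^{-1}a\big)_h=a_h+O(1/n).
\]
As $1/n=o(r)$, we have shown that
\[
\frac{\det M(\beta)}{\det M_0}=\frac{\beta Z(Q)}{2\pi k}\,(1+o(1)),\qquad |\beta|=r .
\]
By Cauchy's formula, the derivative in \eqref{eq:ffder} tends to $Z(Q)/(2\pi k)$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{th:spectral}}

\begin{proof}
The vector $X_k\Psi_0$ has momentum $q_k$. By completeness, $\nu_k$ is supported on the excitation energies of the Bethe states with that momentum. So (i) follows from Proposition \ref{prop:landau}, after decreasing $q_*$ if necessary. In particular, Lemma \ref{lem:tail} and Proposition \ref{prop:normal} are now available.

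Since $S_{-k}=S_k$, we may take $k\ge1$ in (ii) and (iii). The $k$ states in Proposition \ref{prop:ff} are orthonormal. Bessel's inequality therefore gives $\liminf_nS_k\ge kZ(Q)^2=Kk$. This means that $\limsup_n\delta_k\le0$, which proves (ii).

For (iii) we write, with all sums over $0<q_k\le q_*$,
\[
\sum\frac{\delta_k}k=\sum\frac1k-\frac1K\sum\frac{S_k}{k^2}+\frac{C_0}K\sum\frac{q_kS_k}{k^2}.
\]
The first term is $\log n+O(1)$. The second is $-\log n+O(1)$, by Proposition \ref{prop:var} and Lemma \ref{lem:tail}. The third is $O(1)$, because $S_k\le2Kk$.
\end{proof}

\subsection{Proof of Theorem \ref{th:global}}

\begin{proof}
We prove slightly more. Let $\varpi$ be a probability measure on a bounded interval. Let $f(\tau,\cdot)$ be real, with Fourier coefficients that satisfy $\int\sum_kk^2|f_k(\tau)|^2\varpi(\dd\tau)<\infty$ and are bounded in $\tau$ for each $k$. We claim that the centered version of $\int\sum_jf(\tau,\theta_j(\tau))\,\varpi(\dd\tau)$ converges, in the distance $\mathcal W$, to the centered normal law with variance
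\begin{equation}\label{eq:general}
K\sum_k|k|\iint\ee^{-|k||\tau-\tau'|}f_k(\tau)f_{-k}(\tau')\,\varpi(\dd\tau)\varpi(\dd\tau').
\end{equation}
The theorem is the case in which $\varpi$ has finite support.

We have $S_k\le Ck^2$ for all $k\ne0$. For $|q_k|\le q_*$ this follows from Theorem \ref{th:spectral}(i), and otherwise from $S_k\le n^2$. The modes with $|k|>L$ therefore contribute a variance of at most $C\int\sum_{|k|>L}k^2|f_k(\tau)|^2\varpi(\dd\tau)$. This tends to zero as $L\to\infty$, uniformly in $n$.

To the modes with $0<|k|\le L$ we apply Proposition \ref{prop:normal} with $b=2\pi L/n$. For $t=n\tau/(2\pi v)$ we have $v|q_k|t=|k|\tau$. Hence $\Sigma^2$ is the corresponding partial sum of \eqref{eq:general}. The error tends to zero by Theorem \ref{th:spectral}(ii). It remains to let $L\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{th:line}}

\begin{proof}
By Theorem \ref{th:spectral}(iii), the measures $\rho_n$ on $[-q_*,q_*]$ that give mass $\delta_k/|k|$ to the point $q_k\neq0$ have bounded total mass. Passing to a subsequence of the sequence that defines $(\eta_t)$, we may assume that they converge weakly to a finite measure $\rho$.

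Fix a large $\ell$ and let $n\gg\ell$. The function $F_m(\cdot/\ell)$ has Fourier coefficients $f_{m,k}=\frac\ell n\hat F_m(q_k\ell)$. Thus
\[
\sum_mk^2|f_{m,k}|^2=w(q_k\ell),\qquad w(p)=\frac{p^2}{4\pi^2}\sum_m|\hat F_m(p)|^2 .
\]
The function $w$ is continuous, vanishes to second order at $0$, and decays rapidly. Put $b=\ell^{-1/2}$. We apply Proposition \ref{prop:normal} to the modes with $0<|q_k|\le b$, and Lemma \ref{lem:tail} to the higher ones. The squared distance of the centered statistic to $N(0,\Sigma^2)$ is then at most a constant, depending on $N$, times
\[
b\sum_{k\ne0}\frac{w(q_k\ell)}{|k|}+\int w(q\ell)\,\rho_n(\dd q)+\log\ell\,\sup_{|p|\ge\sqrt\ell}w(p).
\]

Now let $n\to\infty$. Then $\Sigma^2$ converges to the variance in the theorem, with the integral restricted to $|p|\le\sqrt\ell$. The distance $\mathcal W$ is lower semicontinuous under convergence in distribution. So the statistic of $(\eta_t)$ satisfies the limiting bound
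\[
\ell^{-1/2}\int\frac{w(p)}{|p|}\,\dd p+\int w(q\ell)\,\rho(\dd q)+\log\ell\,\sup_{|p|\ge\sqrt\ell}w(p).
\]
For every $q$, including $q=0$, we have $w(q\ell)\to0$ as $\ell\to\infty$. By dominated convergence the bound tends to zero.
\end{proof}

\subsection{Proof of Theorem \ref{th:count}}

\begin{proof}
We may assume that $n$ is large. The indicator function of the arc has $|f_k|^2=\sin^2(q_k\ell/2)/(\pi k)^2$. For $0<|q_k|\le q_*$ we have $S_k=K|k|\big(1+O(\delta_k+|q_k|)\big)$. By Theorem \ref{th:spectral}(iii) and Lemma \ref{lem:tail},
\[
\Var\mathcal N_{n,\ell}=\frac{2K}{\pi^2}\sum_{0<q_k\le q_*}\frac{\sin^2(\pi k\ell/n)}{k}+O(1)=\frac K{\pi^2}\log\ell+O(1).
\]
For the Central Limit Theorem we put $b=1/\log\ell$. By Lemma \ref{lem:tail}, the modes with $|q_k|>b$ have variance $O(\log\log\ell)$. For the other modes Proposition \ref{prop:normal} gives $\Sigma^2=K\pi^{-2}\log\ell+O(\log\log\ell)$, and a squared distance of at most
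\[
Cb\log\ell+C\sum_{0<|q_k|\le q_*}\frac{\delta_k}{|k|}=O(1).
\]
The statement follows after division by $\sqrt{\log\ell}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:GFF}}

\begin{proof}
Write $h_n=\sum_kh_{n,k}(\tau)\ee^{\ii k\theta}$ and $\phi=\sum_k\phi_k(\tau)\ee^{\ii k\theta}$. From the Fourier series of the sawtooth function,
\[
h_{n,0}=-\frac n2-\frac1{2\pi}\sum_j\theta_j,\qquad h_{n,k}=\frac{X_{-k}}{2\pi\ii k}\quad(k\ne0),
\]
and
\[
\langle h_n,\phi\rangle_\nabla=2\pi^2\sum_k\int h_{n,-k}\,\big(k^2\phi_k-\phi_k''\big)\,\dd\tau .
\]

The terms with $k\ne0$ form a centered linear statistic of the kind treated in the proof of Theorem \ref{th:global}. By \eqref{eq:general}, the limiting covariance of $h_{n,k}(\tau)$ and $h_{n,-k}(\tau')$ is
\[
\frac K{2\pi^2}\cdot\frac{\ee^{-|k||\tau-\tau'|}}{2|k|}.
\]
The second factor is the Green function of $k^2-\partial_\tau^2$. These terms therefore converge to a normal variable with variance $2\pi^2K\sum_{k\ne0}\int\big(|\phi_k'|^2+k^2|\phi_k|^2\big)\dd\tau$.

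Since $\Psi_0$ is translation invariant, the drifts in \eqref{eq:SDE} sum to zero. Hence $\bar x(t)=\frac1n\sum_j(x_j(t)-x_j(0))$ is a Brownian motion with variance $2|t|/n$. Up to a constant, $h_{n,0}$ equals $-\bar x$. In the time $\tau$ it is thus a Brownian motion with variance $|\tau|/(\pi v)=K|\tau|/(2\pi^2)$. The term $k=0$ is then exactly normal, with variance $2\pi^2K\int|\phi_0'|^2\dd\tau$.

The two parts are asymptotically independent. Indeed, the process $(x_j-\bar x)_j$ solves an autonomous equation driven by the $B_j-\frac1n\sum_iB_i$, so it is independent of $\bar x$. Replacing $x_j$ by $x_j-\bar x$ multiplies $X_k$ by $\ee^{-\ii q_k\bar x}$. On the support of $\phi$ we have $\EE\bar x^2=O(1)$, so this changes $X_k$ by $O(k^2/n)$ in $L^1$. As $\phi$ is smooth, the total change of the pairing tends to zero.

The limiting variance is therefore
\[
2\pi^2K\sum_{k\in\bbZ}\int\big(|\phi_k'|^2+k^2|\phi_k|^2\big)\,\dd\tau=K\|\phi\|_\nabla^2 .\qedhere
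\]
\end{proof}

\end{document}
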